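\documentclass[11pt]{article}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Open Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{On the diameter and the surface energy of Mie and Morse clusters in three dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider ground states of $N$ particles in $\R^3$ interacting through the Mie potential $r^{-2p}-2r^{-p}$ or the Morse potential $e^{-2p(r-1)}-2e^{-p(r-1)}$. For every sufficiently large $p$, we show that their diameter is of order $N^{1/3}$ and that their energy satisfies
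\[
e_*N+cN^{2/3}\le E_N\le e_*N+CN^{2/3},
\]
where $e_*$ is the energy per particle of a relaxed hexagonal close packing. After rescaling, ground states converge along subsequences to a bounded body of constant density. The potentials are not truncated, and no three-body term or lattice constraint is imposed. The proof combines Hales' theorem on twelve-neighbour packings, a bond-by-bond cancellation of the long range forces, and a covering argument. The Lennard-Jones exponent $p=6$ remains open.
\end{abstract}

\section{Introduction}

Let $p>4$, and let $w(r)=r^{-p}$ or $w(r)=e^{-p(r-1)}$. The function
\[
V=w^2-2w
\]
is called the Mie potential in the first case and the Morse potential in the second. It attains its minimum $-1$ at $r=1$, and its well becomes narrower as $p$ grows. The Mie potential with $p=6$ is the Lennard-Jones potential. For a configuration $X=(x_1,\dots,x_N)$ in $\R^3$ we put
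\[
E(X)=\sum_{i<j}V(|x_i-x_j|),\qquad E_N=\inf_X E(X),
\]
and we call $X$ a \emph{ground state} if $E(X)=E_N$.

A ground state with many particles is expected to look like a piece of solid matter. It should be crystalline on the atomic scale, and it should form a single body of size $N^{1/3}$. We refer to Blanc and Lewin \cite{BL} for a survey of these problems. The results closest to ours are the following.
\begin{itemize}
\item The distances between particles in Lennard-Jones ground states are bounded below uniformly in $N$; see Xue \cite{Xue} and Blanc \cite{Blanc}. In the other direction, it is elementary that the diameter is $O(N)$. Explicit upper bounds, obtained by slicing a cluster into layers, are due to Kuznetsov and Sahinidis and were recently refined by Lecomte \cite{Lecomte}.

\item In the plane, Theil \cite{Theil} proved that the triangular lattice has the least energy per particle for a class of potentials with a narrow well. For short range planar potentials, Au Yeung, Friesecke and Schmidt \cite{AFS} showed that rescaled ground states converge to a body of constant density.

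\item In $\R^3$, Flatley and Theil \cite{FT} proved that the face-centred cubic lattice is asymptotically optimal for a class of energies containing a three-body term. For sticky hard spheres, Bezdek \cite{Bezdek} showed that the number of contacts is at most $6N-cN^{2/3}$, and Cicalese, Kreutz and Leonardi \cite{CKL} found the limiting shape when the spheres are confined to a cubic or hexagonal close packing. For the Lennard-Jones energy restricted to lattices, see Luo and Wei \cite{LW}.
\end{itemize}
None of these results gives the expected size of a Mie or Morse cluster, and to our knowledge the following question has not been answered for any value of $p$.

\begin{ques}\label{q:diam}
Is there a constant $C$ such that every ground state of $N$ particles has diameter at most $CN^{1/3}$?
\end{ques}

Our main result gives a positive answer for all large $p$.

\begin{thm}\label{thm:diam}
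There are absolute constants $p_0,c,C>0$ such that, for either potential with $p\ge p_0$, every ground state $X$ of $N\ge2$ particles satisfies
\[
cN^{1/3}\le\diam X\le CN^{1/3}.
\]
\end{thm}

What should prevent long tentacles is surface tension. To use it, one has to show that $E_N$ exceeds the bulk energy by a term of order $N^{2/3}$. An error $\varepsilon N$, however small $\varepsilon$ is, would hide this term. We therefore identify the bulk energy exactly.

Let $\Lambda\subset\R^2\times\{0\}$ be the lattice generated by $(1,0,0)$ and $(\frac12,\frac{\sqrt3}2,0)$, and let $z=(\frac12,\frac{\sqrt3}6,0)$. A \emph{close packing} is a set congruent to
\begin{equation}\label{eq:barlow}
\bigcup_{k\in\Z}\Big(\Lambda+n_kz+k\sqrt{2/3}\,(0,0,1)\Big),\qquad n_k\in\Z,\quad |n_{k+1}-n_k|=1.
\end{equation}
The hexagonal close packing $\HH$ corresponds to $n_k=0$ for even $k$ and $n_k=1$ for odd $k$. For $|a-1|,|b-1|\le0.01$, set
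\[
F(a,b)=\operatorname{diag}\Big(a,\,a,\,\sqrt{(3b^2-a^2)/2}\Big),\qquad
e(a,b)=\frac12\sum_{\xi\in\HH\setminus\{0\}}V(|F(a,b)\xi|).
\]
In $F(a,b)\HH$, each point has six horizontal neighbours at distance $a$ and six oblique neighbours at distance $b$. We fix a minimizer $(a_*,b_*)$ of $e$ on this square and write
\[
e_*=e(a_*,b_*),\qquad \HH_*=F(a_*,b_*)\HH .
\]
Given two sets $X,L$ and a ball $B$, we write $X\approx_tL$ in $B$ if every point of $X\cap B$ is within distance $t$ of $L$, and every point of $L\cap B$ is within distance $t$ of $X$.

\begin{thm}\label{thm:energy}
For $p\ge p_0$ and all $N\ge1$,
\begin{equation}\label{eq:surface}
e_*N+cN^{2/3}\le E_N\le e_*N+CN^{2/3},
\end{equation}
with absolute constants $c,C>0$. Moreover, let $r\ge2$ and $t>0$. For all but $C(p,r,t)N^{2/3}$ particles $x$ of a ground state $X$, there is an isometry $g$ such that $X\approx_tg\HH_*$ in $B_r(x)$.
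\end{thm}

In particular, $\HH_*$ has the least energy per particle among all configurations, periodic or not. Together, the two theorems describe the macroscopic limit. Let $\rho_*$ be the density of $\HH_*$.

\begin{cor}\label{cor:shape}
Let $p\ge p_0$, and let $X_N$ be ground states containing the origin. Along a subsequence, there is a bounded set $\Omega$ of finite perimeter such that
\[
\frac1N\sum_{x\in X_N}\delta_{N^{-1/3}x}\rightharpoonup\rho_*1_\Omega\,dx,
\]
and $N^{-1/3}X_N$ converges in the Hausdorff distance to the support of this measure.
\end{cor}

The threshold $p_0$ comes from a compactness argument and is not explicit. We do not obtain the case $p=6$.

As in \cite{Theil,FT}, we count defects and use rigidity to charge the long range interactions to the nearest neighbour bonds. The three-body term of \cite{FT} is replaced by a theorem of Hales \cite{Hales}, which forces a close packing away from the defects. Two difficulties remain. First, the close packings are distinguished only by the interaction at distance $\sqrt{8/3}$, and this is much weaker than the forces at distance $\sqrt2$. It is, however, stronger than their \emph{square}, which turns out to be enough. Second, the terms linear in the strain must cancel exactly in the bulk. The symmetries of $\HH_*$ make them cancel on each individual bond, so no global reference configuration is needed.

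Section \ref{sec:basic} collects elementary facts about ground states and about $\HH_*$. Section \ref{sec:rigid} contains the rigidity estimates, and Section \ref{sec:expansion} the cancellation of the linear terms. Theorem \ref{thm:energy} is proved in Section \ref{sec:lower}. In Section \ref{sec:diam} we derive an \emph{a priori} estimate for stray particles, which gives Theorem \ref{thm:diam} and Corollary \ref{cor:shape}. We close with some open questions.

\section{Some properties of ground states}\label{sec:basic}From now on $p$ is large, $c$ and $C$ denote positive absolute constants, and $o(\cdot)$ refers to $p\to\infty$. We write $V_-=\max\{-V,0\}$. Both potentials decrease on $(0,1]$, increase on $[1,\infty)$, and satisfy
\begin{gather}
V_-(r)\le2\min\{1,r^{-p}\},\qquad V(r)+1=(1-w(r))^2\ge(r-1)^2\quad\text{if }|r-1|\le\tfrac12,\label{eq:well}\\
|V(r)|+|V'(r)|+|V''(r)|\le Cp^2w(r_0)(r_0/r)^p\quad\text{if }r\ge r_0\ge1.\label{eq:tail}
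\end{gather}
Two exponentially small parameters will appear:
\[
\eta=p^2w(1.35),\qquad\theta=w\big(\sqrt{8/3}\big).
\]
We have $\sqrt{8/3}=1.6329\ldots$, while $1.35^2>1.64$ and $2\cdot0.35>0.64$. Hence, for both potentials,
\begin{equation}\label{eq:scales}
p^2\eta^2+p^2w(1.68)=o(\theta).
\end{equation}
A set is \emph{$d$-separated} if distinct points are at distance at least $d$. The separation argument below is taken from \cite{Theil}.

\begin{lem}\label{lem:gs}
Let $0<\delta<1/2$. If $p\ge p(\delta)$, then ground states exist for all $N$, and each of them is a $(1-\delta)$-separated set of $N$ points. Any two of its points are joined by a chain of its points with steps of length at most $2$.
\end{lem}

\begin{proof}
If the projection of a configuration on a coordinate axis has a gap longer than $1$, shortening the gap to $1$ lowers the energy. We may thus minimize over a compact set, on which $E$ is lower semicontinuous.

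Let $M$ be the largest number of particles of a ground state in a closed ball of diameter $1-\delta$. Every unit cube contains at most $CM$ particles. By \eqref{eq:well}, the interactions involving the $M$ particles of an extremal ball add up to at least $\binom M2V(1-\delta)-CM^2$. This sum is nonpositive, since these particles can be sent to infinity separately. As $V(1-\delta)\to\infty$, we get $M=1$ for large $p$.

Finally, a direct computation gives $V''+2V'/r<0$ for $r\ge2$. If a ground state split into two parts at distance greater than $2$, its energy would be a strictly superharmonic function of a small translation of one part. Such a function has no local minimum.
\end{proof}

\begin{lem}\label{lem:crystal}
For large $p$ we have $|a_*-1|+|b_*-1|\le C\eta$, $\nabla e(a_*,b_*)=0$, and $E_N\le e_*N+CN^{2/3}$. Moreover, for $\ell\in\{a_*,b_*\}$ and $|r-1|\le0.01$,
\begin{equation}\label{eq:convex}
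V(r)\ge V(\ell)+V'(\ell)(r-\ell)+(r-\ell)^2.
\end{equation}
\end{lem}

\begin{proof}
Apart from $a$ and $b$, all distances in $F(a,b)\HH$ exceed $1.38$. By \eqref{eq:tail}, the function $e(a,b)-3V(a)-3V(b)$ is therefore $C\eta$-Lipschitz. From $e_*\le e(1,1)$ and \eqref{eq:well} we obtain
\[
(a_*-1)^2+(b_*-1)^2\le C\eta\,(|a_*-1|+|b_*-1|).
\]
This gives the first bound. The minimum is then interior, so the gradient vanishes.

Let $Y$ consist of $N$ points of $\HH_*$ nearest to the origin, and let $\rho=\max_{x\in Y}|x|\le CN^{1/3}$. All points of $\HH_*$ are equivalent under its symmetries, so
\[
E(Y)-e_*N\le\frac12\sum_{x\in Y}\sum_{y\in\HH_*\setminus Y}V_-(|x-y|)\le C\sum_{x\in Y}(1+\rho-|x|)^{-2}\le CN^{2/3}.
\]

On the interval $|r-1|\le1/(10p)$, which contains $\ell$, we have $V''\ge p^2$, and \eqref{eq:convex} follows. Outside it, $V(r)+1\ge0.09^2$, while the right side of \eqref{eq:convex} is at most $-1+0.01^2+o(1)$.
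\end{proof}

\section{Close packings and rigidity}\label{sec:rigid}

We use two results from discrete geometry. The second one was conjectured by Fejes T\'oth.

\begin{thm}[Sch\"utte--van der Waerden \cite{SW}; Hales \cite{Hales}, see also B\"or\"oczky--Szab\'o \cite{BS}]\label{thm:hales}
In a nonempty $1$-separated set $L\subset\R^3$, every point has at most twelve points of $L$ at distance $1$. If every point has exactly twelve, then $L$ is a close packing.
\end{thm}

We also need some elementary properties of the sets \eqref{eq:barlow}.
\begin{itemize}
\item A point of the $k$th layer has $12$ points at distance $1$ and $6$ at distance $\sqrt2$. It has one point at distance $\sqrt{8/3}$ for each of the equalities $n_{k+2}=n_k$, $n_{k-2}=n_k$ that holds. All other distances are at least $\sqrt3$.

\item A close packing is the vertex set of a face-to-face tiling of $\R^3$ by regular tetrahedra and octahedra, which we call \emph{cells}. Their \emph{edges} are the pairs at distance $1$. Every point of $\R^3$ is within $1/\sqrt2$ of a vertex. The cells and edges of $\HH_*$ are the images of those of $\HH$.

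\item An orthogonal map sending $\HH\cap B_2$ into $\HH$ permutes the two points at distance $\sqrt{8/3}$. It therefore preserves the vertical axis and the triangular prism formed by the six oblique neighbours. These maps form a group $\Gamma_0$ of order $12$. It preserves $\HH$ and is transitive on the horizontal neighbours and on the oblique neighbours.
\end{itemize}
Translations and the reflection through the midpoint of an oblique edge show that the symmetry group of $\HH$ is transitive on its points. Conjugating this group by $F(a_*,b_*)$ gives a group $\Gamma$ of isometries preserving $\HH_*$. It is transitive on the points, on the horizontal edges, and on the oblique edges, and the stabilizer of $0$ is $\Gamma_0$.

For an edge $\beta=\{\xi,\xi'\}$ and a displacement field $v$, put
\[
D_\beta v=\frac{\xi-\xi'}{|\xi-\xi'|}\cdot(v_\xi-v_{\xi'}).
\]
An \emph{infinitesimal motion} is an affine map of $\R^3$ with skew-symmetric linear part.

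\begin{lem}\label{lem:linear}
Let $L$ be a close packing or a congruent copy of $\HH_*$. Let $v$ be defined on the vertices of the cells that meet an open ball of radius $\rho\ge1$, and suppose $|D_\beta v|\le s$ on the edges of these cells. Then there is an infinitesimal motion $m$ with $|v-m|\le C\rho^2s$ at all these vertices.
\end{lem}

\begin{proof}
Convex polyhedra with triangular faces are infinitesimally rigid \cite{Dehn}. Thus on each cell $v$ is within $Cs$ of an infinitesimal motion. The constant is uniform because the cells are close to regular. If two cells share a triangular face $T$, their motions differ at $y$ by at most $Cs(1+\dist(y,T))$. A generic segment inside the ball joins any two of our cells through at most $C\rho$ such faces. Adding the differences gives the claim.
\end{proof}

If $X$ and $L$ are $0.9$-separated and $X\approx_tL$ in $B$ with $t\le0.1$, then each $\xi\in L\cap B$ is within $t$ of exactly one point $x_\xi\in X$. We say that $\xi$ and $x_\xi$ are \emph{matched}.

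\begin{lem}\label{lem:local}
There is an absolute constant $t_0\in(0,0.01)$ such that the following statements hold for large $p$.
\begin{itemize}
\item[(a)] Let $L$ be as in Lemma \ref{lem:linear}, let $X$ be $0.9$-separated, and let $X\approx_{t_0}L$ in $B_{12}(x)$. Suppose that $\big||x_\xi-x_{\xi'}|-|\xi-\xi'|\big|\le s$ for all edges $\{\xi,\xi'\}\subset B_{11}(x)$. Then there is an isometry $g$ such that $|x_\xi-g\xi|\le Cs$ for $\xi\in L\cap B_8(x)$, and $X\approx_{Cs}gL$ in $B_7(x)$.

\item[(b)] Let $\zeta\in\HH_*$, and suppose that an isometry $g$ maps each point of $\HH_*\cap B_3(\zeta)$ to within $t\le t_0$ of $\HH_*$. Then there is $\gamma\in\Gamma$ with $|gy-\gamma y|\le Ct(1+|y-\zeta|)$ for all $y\in\R^3$.
\end{itemize}
\end{lem}

\begin{proof}
(a) On the vertices of the cells meeting $B_9(x)$, write $x_\xi=g(\xi+v_\xi)$, where the isometry $g$ minimizes $\|v\|^2=\sum|v_\xi|^2$. Then $\|v\|\le Ct_0$, and $v$ is orthogonal to all infinitesimal motions. Since $|D_\beta v|\le s+C\|v\|^2$, Lemma \ref{lem:linear} gives $\|v\|\le C(s+\|v\|^2)$. Hence $\|v\|\le Cs$ if $t_0$ is small. The last assertion follows because $g$ moves the points of $B_8(x)$ by at most $Ct_0$.

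(b) After composing with elements of $\Gamma$, we may assume that $\zeta=0$ and $|g0|\le t$. As $t\to0$ and $p\to\infty$, every limit of such maps $g$ is orthogonal and sends $\HH\cap B_2$ into $\HH$, so it lies in $\Gamma_0$. Hence there is $\gamma\in\Gamma_0$ with $|g-\gamma|\le0.1$ on $B_2$. For $\xi\in\HH_*\cap B_2$, the point of $\HH_*$ nearest to $g\xi$ is then $\gamma\xi$, and so $|g\xi-\gamma\xi|\le t$. These points include the vertices of a nearly regular tetrahedron, and $g-\gamma$ is affine.
\end{proof}

Fix $\kappa=t_0/2$. In a $(1-\delta)$-separated set, a \emph{bond} is a pair of points at distance at most $1+\delta$.

\begin{lem}\label{lem:compact}
There are absolute constants $\delta\in(0,\kappa)$ and $R\ge20$ such that, in every $(1-\delta)$-separated set $X$, each point has at most twelve bonds. If $x\in X$ and all points of $X\cap B_R(x)$ have twelve bonds, then $X\approx_\kappa L$ in $B_{20}(x)$ for some close packing $L\ni x$.
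\end{lem}

\begin{proof}
Otherwise, take counterexamples $X_j$ with $x_j=0$, $\delta_j\to0$ and $R_j\to\infty$. A subsequence converges locally to a $1$-separated set $L\ni0$. If the origin has thirteen bonds in each $X_j$, we contradict the first part of Theorem \ref{thm:hales}. In the other case, every point of $L$ has twelve points at distance $1$. Then $L$ is a close packing, and $X_j\approx_\kappa L$ in $B_{20}$ for large $j$.
\end{proof}

We fix these $\delta$ and $R$. Until the end of Section \ref{sec:lower}, $X$ is a $(1-\delta)$-separated set of $N$ points, which we call atoms. An atom $x$ is
\begin{itemize}
\item \emph{deficient} if it has fewer than twelve bonds;
\item \emph{regular} if $B_R(x)$ contains no deficient atom;
\item \emph{faulted} if it is regular and the number $n(x)$ of atoms at distance in $(1.6,1.68)$ from $x$ is less than $2$;
\item \emph{hexagonal} if all atoms in $B_{20}(x)$ are regular and not faulted.
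\end{itemize}
Let $N_d$, $N_f$ and $N'$ count the deficient, the faulted and the non-hexagonal atoms. By separation, at most $CN_d$ atoms are irregular, and
\begin{equation}\label{eq:count}
N'\le C(N_d+N_f).
\end{equation}

Let $x$ be regular, with $L$ as in Lemma \ref{lem:compact}. Exactly twelve other atoms lie within $1.4$ of $x$, so all of them are bonded to $x$. Also, $n(x)$ is the number of points of $L$ at distance $\sqrt{8/3}$ from $x$.

If $x$ is hexagonal, every point of $L\cap B_{17}(x)$ has two points at distance $\sqrt{8/3}$. Thus $n_{k\pm2}=n_k$ for all layers within $16$ of $x$, and $L$ agrees with a copy of $\HH$ in $B_{16}(x)$. For large $p$ it follows that
\begin{equation}\label{eq:hexchart}
X\approx_{t_0}g\HH_*\quad\text{in }B_{15}(x),\quad\text{for some isometry }g.
\end{equation}
The \emph{axis} of a hexagonal atom $x$ is the line through the two atoms counted by $n(x)$. A bond at $x$ is \emph{horizontal} if it makes an angle larger than $60^\circ$ with the axis, and \emph{oblique} otherwise. In $\HH$ these angles are $90^\circ$ and about $35^\circ$. So the type of a bond agrees with that of the edge matched with it, and two hexagonal endpoints assign the same type.

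For a bond $\beta$ with a hexagonal endpoint, let $\ell_\beta=a_*$ if it is horizontal and $\ell_\beta=b_*$ if it is oblique. For all other bonds, let $\ell_\beta=1$. Denoting the length of $\beta$ by $|\beta|$, we define
\[
s_\beta=|\beta|-\ell_\beta,\qquad Q=\sum_\beta s_\beta^2,\qquad \mathcal D=N'+Q.
\]
For $r\ge2$, let $s_r(x)$ be the maximum of $|s_\beta|$ over the bonds in $B_{20r}(x)$. Let $G_r$ be the set of atoms $x$ such that all atoms in $B_{20r}(x)$ are hexagonal and $s_r(x)\le c_0r^{-3}$. Here $c_0$ is a small absolute constant, determined in the next two lemmas. By separation and Chebyshev's inequality,
\begin{equation}\label{eq:bad}
\sum_{x\in X}s_r(x)^2\le Cr^3Q,\qquad\#(X\setminus G_r)\le Cr^9\mathcal D.
\end{equation}

\begin{lem}\label{lem:chart}
If $x\in G_r$, there is an isometry $g_x$ such that $X\approx_tg_x\HH_*$ in $B_{10r}(x)$ with $t=Cr^2s_r(x)$, and $x$ is matched with $g_x0$.
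\end{lem}

\begin{proof}
Put $s=s_r(x)$. By \eqref{eq:hexchart} and Lemma \ref{lem:local}(a), for every atom $y\in B_{10r+2}(x)$ there is an isometry $f_y$ with $X\approx_{Cs}f_y\HH_*$ in $B_7(y)$. We may replace $f_y$ by $f_y\gamma$ for any $\gamma\in\Gamma$. We take $g_x=f_x$, normalized so that $x$ is matched with $g_x0$.

If $|y-y'|\le3$, then Lemma \ref{lem:local}(b) applies to $f_y^{-1}f_{y'}$. After composing $f_{y'}$ with an element of $\Gamma$, we get
\begin{equation}\label{eq:step}
|f_{y'}f_y^{-1}q-q|\le Cs(1+|q-y'|)\quad\text{for all }q\in\R^3.
\end{equation}
Given $q\in B_{10r}(x)$, divide the segment from $x$ to $q$ by points $x=q_0,\dots,q_k=q$ with spacing at most $1$ and $k\le11r$. Starting from $y_0=x$, the approximation in $B_7(y_i)$ provides an atom $y_{i+1}$ within $1$ of $q_{i+1}$. Then $|y_{i+1}-y_i|\le3$, and we arrange \eqref{eq:step} successively along this chain.

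For isometries $h_i$ one has $|h_k\cdots h_1q'-q'|\le\sum_i|h_iq'-q'|$. Therefore $f_{y_k}g_x^{-1}$ and its inverse move the points of $B_2(q)$ by at most $Cr^2s$, which is less than $0.1$ if $c_0$ is small. Recall that $X\approx_{Cs}f_{y_k}\HH_*$ in $B_7(y_k)$. If $q\in X$, it follows that $q$ is within $Cr^2s$ of $g_x\HH_*$. If $q\in g_x\HH_*$, it follows that $q$ is within $Cr^2s$ of $X$.
\end{proof}

\section{An expansion around the crystal}\label{sec:expansion}

For a function $\varphi$ on $(0,\infty)$, set
\[
\Sigma_\varphi(x)=\frac12\sum_{y\in X\setminus\{x\}}\varphi(|x-y|),\qquad
e_\varphi(a,b)=\frac12\sum_{\xi\in\HH\setminus\{0\}}\varphi(|F(a,b)\xi|).
\]
When the arguments are omitted, $e_\varphi$ and $\nabla e_\varphi$ are evaluated at $(a_*,b_*)$. We also define $T=(T_a,T_b)$ by
\[
T_a=\frac16\sum_{x\text{ hexagonal}}\ \sum_{\substack{\beta\ni x\\ \text{horizontal}}}s_\beta,\qquad
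T_b=\frac16\sum_{x\text{ hexagonal}}\ \sum_{\substack{\beta\ni x\\ \text{oblique}}}s_\beta.
\]
The next lemma says that, to first order, every pair interaction sees the strain only through these two numbers.

\begin{lem}\label{lem:expansion}
Let $r\ge2$, and let $\varphi\in C^2(\R)$ be supported in $[1,r]$. Then
\[
\Big|\sum_{x\in G_r}\big(\Sigma_\varphi(x)-e_\varphi\big)-\nabla e_\varphi\cdot T\Big|\le Cr^{14}\|\varphi\|_{C^2}\sqrt{Q\mathcal D}.
\]
\end{lem}

\begin{proof}
We may assume $\|\varphi\|_{C^2}=1$.

\emph{Step 1: coefficients on the crystal.} Let $\mathcal U$ and $\mathcal B$ be the vertices and the edges of the cells of $\HH_*$ that meet $B_{r+1}$. They lie in $B_{r+3}$. For $v:\mathcal U\to\R^3$, let
\[
\Phi(v)=\frac12\sum_{\xi\in\mathcal U\setminus\{0\}}\varphi'(|\xi|)\frac{\xi}{|\xi|}\cdot(v_\xi-v_0).
\]
This functional vanishes on infinitesimal motions. By Lemma \ref{lem:linear}, $|\Phi(v)|\le Cr^5\max_{\mathcal B}|D_\beta v|$. The Hahn--Banach theorem gives numbers $c_\beta$ such that
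\begin{equation}\label{eq:rep}
\Phi(v)=\sum_{\beta\in\mathcal B}c_\beta D_\beta v,\qquad\sum_{\beta\in\mathcal B}|c_\beta|\le Cr^5.
\end{equation}
Since $\Phi$ and $\mathcal B$ are invariant under $\Gamma_0$, we can average over this group and assume that $c$ is invariant too. Put $c_\beta=0$ for $\beta\notin\mathcal B$. For $\zeta\in\HH_*$, the numbers $c^\zeta_\beta=c_{\gamma^{-1}\beta}$ then do not depend on the choice of $\gamma\in\Gamma$ with $\gamma0=\zeta$.

The sum $\sum_\zeta c^\zeta_\beta$ is a $\Gamma$-invariant function of $\beta$. It therefore takes one value $\tau_a$ on all horizontal edges and one value $\tau_b$ on all oblique edges. There are three horizontal edges per point, so summing over a period cell gives $3\tau_a=\sum_{\beta\text{ horizontal}}c_\beta$.

Now apply \eqref{eq:rep} to $v_\xi=(\partial_aF)F^{-1}\xi$. Then $\Phi(v)=\partial_ae_\varphi$, and $D_\beta v$ equals $1$ on horizontal edges and $0$ on oblique edges. The same reasoning applies to $b$. Hence
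\begin{equation}\label{eq:tau}
3\tau_a=\partial_ae_\varphi,\qquad3\tau_b=\partial_be_\varphi.
\end{equation}

\emph{Step 2: one atom.} Let $x\in G_r$. For $\xi\in\mathcal U$, write the atom matched with $g_x\xi$ as $g_x(\xi+v_\xi)$. By Lemma \ref{lem:chart}, $|v|_\infty\le Cr^2s_r(x)$. Each edge $\beta_0\in\mathcal B$ is matched with a bond $\beta$ of the same type, and $s_\beta=D_{\beta_0}v+O(|v|_\infty^2)$. We set $c(x,\beta)=c_{\beta_0}$ for these bonds and $c(x,\beta)=0$ for all others. Taylor's formula and \eqref{eq:rep} give
\begin{equation}\label{eq:taylor}
\Sigma_\varphi(x)-e_\varphi=\Phi(v)+O(r^3|v|_\infty^2)=\sum_\beta c(x,\beta)s_\beta+O\big(r^9s_r(x)^2\big).
\end{equation}
By \eqref{eq:bad}, the errors add up to at most $Cr^{12}Q$.

\emph{Step 3: one bond.} Call a bond \emph{deep} if all atoms within $4r$ of its endpoints belong to $G_r$. Let $\beta$ be deep, let $y$ be one of its endpoints, and let $\beta_1$ be the edge of $\HH_*$ that corresponds to $\beta$ under $g_y$.

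Consider an atom $x\in B_{4r}(y)$, matched with $g_y\zeta$. Lemma \ref{lem:local}(b) applies to $g_y^{-1}g_x$ near $0$, with $t=Cc_0/r$. It gives $\gamma\in\Gamma$ such that $|g_x\xi-g_y\gamma\xi|\le Cc_0$ for $\xi\in\mathcal U$. If $c_0$ is small, $g_x\xi$ and $g_y\gamma\xi$ are matched with the same atom. Thus $\gamma0=\zeta$ and $c(x,\beta)=c^\zeta_{\beta_1}$.

Atoms outside $B_{4r}(y)$ have $c(x,\beta)=0$, and every $\zeta$ with $c^\zeta_{\beta_1}\ne0$ corresponds to an atom in this ball. Consequently,
\[
\sum_{x\in G_r}c(x,\beta)=\sum_{\zeta\in\HH_*}c^\zeta_{\beta_1}.
\]
By \eqref{eq:tau}, this is exactly the coefficient of $s_\beta$ in $\nabla e_\varphi\cdot T$.

For a bond that is not deep, both coefficients are bounded by $Cr^8$. By \eqref{eq:bad}, there are at most $Cr^{12}\mathcal D$ such bonds. The Cauchy--Schwarz inequality bounds the sum of their $|s_\beta|$ by $Cr^6\sqrt{Q\mathcal D}$. We conclude by summing \eqref{eq:taylor} over $G_r$ and using $Q\le\mathcal D$.
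\end{proof}

\section{A bound from below}\label{sec:lower}

We can now compare the energy with that of the crystal, with no error proportional to $N$.

\begin{prop}\label{prop:lower}
For large $p$, every $(1-\delta)$-separated set $X$ of $N$ points satisfies
\[
E(X)\ge e_*N+\tfrac14\big(N_d+\theta N_f+Q\big).
\]
\end{prop}

\begin{proof}
Choose smooth functions $\chi_j\ge0$, $j\ge1$, with uniformly bounded $C^2$ norms, whose sum is at most $1$ and equals $1$ on $[1.38,\infty)$. We require that $\chi_1$ be supported in $(1.35,1.7)$ and equal to $1$ on $[1.38,1.68]$. For $j\ge2$, we require that $\chi_j$ be supported in $(\max\{1.68,2^{j-2}\},2^j)$. Put $V_j=\chi_jV$. By \eqref{eq:tail} and \eqref{eq:scales},
\begin{equation}\label{eq:norms}
\|V_1\|_{C^2}\le C\eta,\qquad\sum_{j\ge2}2^{14j}\|V_j\|_{C^2}\le Cp^2w(1.68)=o(\theta).
\end{equation}
Let $e_0(a,b)=3V(a)+3V(b)$ and $e_j=e_{V_j}$. By Lemma \ref{lem:crystal}, at $(a_*,b_*)$ we have
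\begin{equation}\label{eq:equilibrium}
\sum_{j\ge0}e_j=e_*,\qquad\sum_{j\ge0}\nabla e_j=0.
\end{equation}
Pairs at distance in $(1+\delta,1.38)$ consist of irregular atoms, so there are at most $CN_d$ of them. Each has $|V|\le2w(1+\delta)=o(1)$. Hence
\begin{equation}\label{eq:split}
E(X)\ge\sum_\beta V(|\beta|)+\sum_{j\ge1}\sum_{x\in X}\Sigma_{V_j}(x)-o(1)N_d.
\end{equation}

\emph{The bonds.} A hexagonal atom $x$ has six bonds of each type, and \eqref{eq:convex} gives
\[
\frac12\sum_{\beta\ni x}V(|\beta|)-e_0\ge\frac12\sum_{\beta\ni x}\big(V'(\ell_\beta)s_\beta+s_\beta^2\big).
\]
For any other atom we use \eqref{eq:well}, the bound $e_0\le-6+Cp^2\eta^2$, and $(|\beta|-1)^2\ge\frac12s_\beta^2-C\eta^2$. Since there are at most twelve bonds at $x$, we get
\[
\frac12\sum_{\beta\ni x}V(|\beta|)-e_0\ge\frac12\,1_{\{x\text{ deficient}\}}+\frac14\sum_{\beta\ni x}s_\beta^2-Cp^2\eta^2.
\]
Summing over all atoms and using \eqref{eq:scales},
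\begin{equation}\label{eq:near}
\sum_\beta V(|\beta|)-Ne_0\ge\nabla e_0\cdot T+\tfrac12N_d+\tfrac12Q-o(\theta)\mathcal D.
\end{equation}

\emph{The second and third neighbours.} Let $x$ be regular, and let $L$ be the close packing from Lemma \ref{lem:compact}. The edges of $L$ in $B_{11}(x)$ are matched with bonds, whose lengths differ from $1$ by at most $s_2(x)+C\eta$. By Lemma \ref{lem:local}(a) and \eqref{eq:norms},
\[
\Sigma_{V_1}(x)\ge3V(\sqrt2)+\frac{n(x)}2V\big(\sqrt{8/3}\big)-C\eta\big(s_2(x)+\eta\big).
\]
On the other hand, $e_1\le3V(\sqrt2)+V(\sqrt{8/3})+C\eta^2$ by Lemma \ref{lem:crystal}. Since $n(x)\le2$ and $V(\sqrt{8/3})\le-\theta$, we obtain
\[
\Sigma_{V_1}(x)-e_1\ge\frac\theta2\,1_{\{x\text{ faulted}\}}-C\eta s_2(x)-C\eta^2.
\]
We use this bound for the regular atoms outside $G_2$, which include all faulted atoms. For the irregular atoms we use $\Sigma_{V_1}(x)-e_1\ge-C\eta$, and on $G_2$ we use Lemma \ref{lem:expansion}. With \eqref{eq:bad} and the Cauchy--Schwarz inequality, this gives
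\begin{equation}\label{eq:mid}
\sum_{x\in X}\Sigma_{V_1}(x)-Ne_1\ge\nabla e_1\cdot T+\frac\theta2N_f-C\eta N_d-C\eta\sqrt{Q\mathcal D}-C\eta^2\mathcal D.
\end{equation}

\emph{The remaining pairs.} Let $j\ge2$ and $r=2^j$. On $G_r$ we apply Lemma \ref{lem:expansion}. Elsewhere we use $|\Sigma_{V_j}(x)-e_j|\le Cr^3\|V_j\|_{C^2}$ together with \eqref{eq:bad}. Thus
\begin{equation}\label{eq:far}
\sum_{x\in X}\Sigma_{V_j}(x)-Ne_j\ge\nabla e_j\cdot T-C2^{14j}\|V_j\|_{C^2}\mathcal D.
\end{equation}

Insert \eqref{eq:near}, \eqref{eq:mid} and \eqref{eq:far} into \eqref{eq:split}. The terms containing $T$ cancel by \eqref{eq:equilibrium}. We also have $C\eta\sqrt{Q\mathcal D}\le\frac18Q+C\eta^2\mathcal D$. In view of \eqref{eq:scales} and \eqref{eq:norms}, we arrive at
\[
E(X)-e_*N\ge\big(\tfrac12-o(1)\big)N_d+\frac\theta2N_f+\tfrac38Q-o(\theta)\mathcal D.
\]
By \eqref{eq:count}, $\mathcal D\le C(N_d+N_f)+Q$, so the last term is absorbed for large $p$.
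\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
The upper bound is part of Lemma \ref{lem:crystal}. Let $X$ be a ground state. It is $(1-\delta)$-separated by Lemma \ref{lem:gs}. Set
\[
U=\bigcup_{x\in X}B_1(x),
\]
so that $|U|\ge cN$. If $x$ is regular, every point of $\partial B_1(x)$ is within $1/\sqrt2+\kappa<1$ of an atom. Hence $\partial U$ is covered by the unit spheres around the irregular atoms. By the isoperimetric inequality,
\begin{equation}\label{eq:perimeter}
cN^{2/3}\le\operatorname{Per}(U)\le CN_d.
\end{equation}
Proposition \ref{prop:lower} now gives the lower bound in \eqref{eq:surface}. Combined with the upper bound, it also gives
\begin{equation}\label{eq:defects}
N_d+\theta N_f+Q\le CN^{2/3}.
\end{equation}
By \eqref{eq:count} and \eqref{eq:bad}, all but $C(p,r,t)N^{2/3}$ atoms belong to $G_r$ and satisfy $Cr^2s_r(x)\le t$. Lemma \ref{lem:chart} applies to these atoms.
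\end{proof}

\section{A diameter estimate and the limiting body}\label{sec:diam}

The bounds \eqref{eq:surface} prevent any part of a ground state from being spread out, because that part could be removed and reassembled far away as a compact cluster. We apply this observation on a decreasing sequence of scales. The selection of cubes in the proof is a discrete version of Almgren's nucleation lemma; see \cite[Chapter 29]{Maggi}.

\begin{prop}\label{prop:stray}
Let $p\ge p_0$, let $X$ be a ground state, and let $Z\subset\R^3$ contain a point of $X$. If $\#(X\setminus Z)\le m$ with $m\ge1$, then
\[
\dist(x,Z)\le Cm^{1/3}\quad\text{for every }x\in X.
\]
\end{prop}

\begin{proof}
Put $\ell=m^{1/3}$. We first show that at most $m/2$ atoms lie outside the union of the closed $\ell$-neighbourhood of $Z$ and a bounded number of cubes of side $\ell$.

Choose $t$ uniformly in $[0,\ell]$, and choose a grid of cubes $K$ of side $\ell$ with a uniformly distributed offset. Let $A=\{x\in X:\dist(x,Z)>t\}$, and partition $X$ into $X\setminus A$ and the sets $A\cap K$. A pair $\{x,y\}$ can be split by this partition only if one of its points lies in $X\setminus Z$, and it is split with probability at most $C|x-y|/\ell$. By separation and \eqref{eq:well},
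\[
\sum_{y\in X\setminus\{x\}}|x-y|\,V_-(|x-y|)\le C\quad\text{for every }x\in X.
\]
So we can fix $t$ and the grid in such a way that the sum of $V_-$ over the split pairs is at most $Cm/\ell=Cm^{2/3}$.

Write $m_K=\#(A\cap K)$. Replacing $A$ by a distant ground state with the same number of particles gives
\[
E(X\setminus A)+E_{\#A}\ge E(X)\ge E(X\setminus A)+\sum_KE_{m_K}-Cm^{2/3}.
\]
When we insert \eqref{eq:surface}, the bulk terms cancel, and we are left with
\[
\sum_Km_K^{2/3}\le C_1m^{2/3}
\]
for an absolute constant $C_1$. The cubes with $m_K\le m/(2C_1)^3$ therefore contain at most $m/2$ points of $A$ in total. There are at most $(2C_1)^3$ other cubes. This proves the first claim.

We now replace $Z$ by the enlarged set and repeat, with $m_j=2^{-j}m$ in place of $m$, as long as $m_j\ge1$. At the end no atom is left outside. A cube added at step $j$ is later enlarged by at most $\sum_{i>j}m_i^{1/3}\le Cm_j^{1/3}$. Hence $X$ is covered by the $Cm^{1/3}$-neighbourhood of $Z$ and by sets $S_i$ with
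\[
\sum_i(\diam S_i+2)\le C\sum_jm_j^{1/3}\le Cm^{1/3}.
\]
By the last part of Lemma \ref{lem:gs}, the values of $\dist(\cdot,Z)$ on $X$ start at $0$ and have no gap longer than $2$. The values taken on $S_i$ lie in an interval of length $\diam S_i$. The largest value is therefore at most $Cm^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
For the upper bound, apply Proposition \ref{prop:stray} with $Z$ a single atom and $m=N$. The lower bound follows from separation.
\end{proof}

The passage to a limiting body uses Voronoi cells and compactness in $BV$, as in \cite{AFS}.

\begin{proof}[Proof of Corollary \ref{cor:shape}]
Let $U_N=\bigcup_{x\in X_N}B_1(x)$. By Theorem \ref{thm:diam}, \eqref{eq:perimeter} and \eqref{eq:defects}, the sets $N^{-1/3}U_N$ lie in a fixed ball and have bounded perimeter. A subsequence converges in $L^1$ to a bounded set $\Omega$ of finite perimeter.

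Let $W_x$ be the intersection of $B_1(x)$ with the Voronoi cell of $x$. These sets partition $U_N$ up to a null set. If $X_N\approx_tg\HH_*$ in $B_4(x)$, then $|W_x|$ differs from $1/\rho_*$ by a quantity that tends to zero with $t$. Theorem \ref{thm:energy} thus yields
\[
\frac1N\sum_{x\in X_N}\big|\rho_*|W_x|-1\big|\to0.
\]
Since the sets $N^{-1/3}W_x$ have diameter at most $2N^{-1/3}$, the empirical measures converge to $\rho_*1_\Omega\,dx$.

Let $S$ be the support of this measure. By weak convergence, every point of $S$ is a limit of points of $N^{-1/3}X_N$. Conversely, let $S_\varepsilon$ be the $\varepsilon$-neighbourhood of $S$. The fraction of atoms outside $Z=N^{1/3}S_\varepsilon$ tends to zero. By Proposition \ref{prop:stray}, $N^{-1/3}X_N\subset S_{2\varepsilon}$ for large $N$.
\end{proof}

\section{Discussion and open questions}

The proof of Proposition \ref{prop:stray} uses only separation, the chain property in Lemma \ref{lem:gs}, the decay condition $p>4$, and the bounds \eqref{eq:surface}. For the Lennard-Jones potential, separation is known \cite{Xue,Blanc}, and the chain property follows from the same computation as above. Open Question \ref{q:diam} for $p=6$ would therefore follow from a positive answer to the next question.

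\begin{ques}
For the Lennard-Jones potential, let $e_\infty=\lim_{N\to\infty}E_N/N$. Is $E_N-e_\infty N$ comparable to $N^{2/3}$?
\end{ques}

Our argument does not reach this case. When $p=6$, the interactions just beyond the bond length are not small compared with the cost of a missing bond, and Lemma \ref{lem:compact} gives no control on them.

Even for large $p$, Theorem \ref{thm:energy} allows grain boundaries and stacking faults of total area $O(N^{2/3})$. Their energy is of the same order as that of the free surface, so excluding them would require sharp constants.

\begin{ques}
For large $p$, does $N^{-2/3}(E_N-e_*N)$ converge? Is the set $\Omega$ in Corollary \ref{cor:shape} the Wulff shape of a single crystal of $\HH_*$?
\end{ques}

\end{document}
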